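\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newcommand\A{{\mathbb A}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\Fp{{\overline{\mathbb F}_p}}
\newcommand\xh{{\hat{x}}}
\newcommand\OO{{\mathcal O}}
\newcommand\MM{{\mathcal M}}
\newcommand\UU{{\mathcal U}}
\newcommand\sA{{\mathcal A}}
\newcommand\sP{{\mathcal P}}
\newcommand\ddc{{\sqrt{-1}\,\partial\bar\partial}}
\newcommand\uAut{{\underline{\operatorname{Aut}}}}
\renewcommand\k{{\bf k}}
\def\Aut{\operatorname{Aut}}
\def\Nrd{\operatorname{Nrd}}
\def\Car{\operatorname{Car}}
\def\Ric{\operatorname{Ric}}
\def\Exp{\operatorname{Exp}}
\def\gr{\operatorname{gr}}
\def\lt{\operatorname{lt}}
\def\vol{\operatorname{vol}}
\def\Spec{\operatorname{Spec}}

\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}

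\title{Quantization of polynomial symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We prove that the Weyl algebra and its Poisson counterpart have canonically
isomorphic automorphism groups over every seminormal $\Q$-algebra. The
isomorphism depends polynomially on the Planck constant, and modulo every
large prime it is given by the action on the center. We also prove that every
Morita autoequivalence of the complex Weyl algebra comes from an
automorphism. The proof combines reduced norms in finite characteristic with
a curvature estimate on projective space.

\section{Introduction}

Our purpose is to prove the following theorem.

\begin{thm}\label{thm:iso}
For every $n\ge1$ and every seminormal commutative $\Q$-algebra $R$ there is
a group isomorphism
$$\Aut(A_{n,R})\simeq\Aut(P_{n,R})\,\,.$$
It is functorial in $R$, preserves degrees, and commutes with stabilization
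in $n$.
\end{thm}

The Weyl algebra $A_{n,R}$ has generators $\xh_1,\dots,\xh_{2n}$ and relations
$[\xh_i,\xh_j]=\omega_{ij}$, where $\omega_{ij}=\delta_{i,n+j}-\delta_{n+i,j}$.
The Poisson algebra $P_{n,R}$ is $R[x_1,\dots,x_{2n}]$ with
$\{x_i,x_j\}=\omega_{ij}$. Automorphisms are $R$-linear. Fields and normal
domains are seminormal. Some restriction on $R$ is unavoidable, since the two
group ind-schemes have different Lie algebras \cite[Section 3]{BK}.

Our second result concerns bimodules (on which $\C$ acts centrally).

\begin{thm}\label{thm:morita}
Every invertible $A_{n,\C}$-bimodule comes from a unique automorphism of
$A_{n,\C}$. Hence the group of Morita autoequivalences of $A_{n,\C}$ is
isomorphic to $\Aut(P_{n,\C})$.
\end{thm}

Belov-Kanel and Kontsevich \cite{BK} proved that the subgroups of {\it tame}
automorphisms over $\C$ are isomorphic, and conjectured the same for the full
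groups. They used the action on the center modulo $p$, as did Tsuchimoto
\cite{Ts}. Theorems \ref{thm:iso} and \ref{thm:morita}, together with the
more precise Theorem \ref{thm:graph} below, prove Conjectures 1--4, 6 and 7 of
\cite{BK} (Conjecture 5 is stated there as a reformulation of Conjecture 4).
They also answer the questions of \cite{BK} on seminormalizations, for large
$p$, and on Morita autoequivalences.

The closest later work is the following. Kanel-Belov, Elishev and Yu announced
the case $R=\C$ of Theorem \ref{thm:iso} in the preprints \cite{KEY1,KEY2},
using approximation by tame automorphisms. In \cite{KEY3} they assume this
case and treat the independence of the infinite prime, working with
normalizations of the automorphism schemes. The extension to other fields is
stated there with the proofs postponed. Dodd \cite{Do} derived the last
assertion of Theorem \ref{thm:morita} from a general quantization theorem for
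Lagrangian subvarieties. Kanel-Belov and Fedorov \cite{KF} have recently given
counterexamples to that general theorem. We use no result from these
preprints.

\subsection{The idea of the proof}

Let $g$ be a symplectomorphism and $F_j=g(x_j)$. In characteristic $p$ the
reduced norm assigns to an element of the Weyl algebra an order of pole along
every divisor at infinity. If the Poisson bracket vanishes along the divisor
in the logarithmic sense, the element also has a commutative leading term
there (Section \ref{sec:val}). To quantize $g$ it is enough to find elements
with the same leading terms as the $F_j$, along the hyperplane at infinity of
the coordinates $F$.

We find them by counting dimensions. Start with the elements of degree $\le d$
in both algebras, and lower the permitted poles one at a time until nothing is
left. If only divisors of the above kind are met, the Weyl algebra loses at
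each step at most as many dimensions as the polynomial algebra. The totals
agree, so all leading terms occur (Section \ref{sec:lift}). Sections
\ref{sec:metric} and \ref{sec:div} show how to lower the poles so that no
other divisor is met.

\section{The correspondence between the ind-schemes}\label{sec:corr}

Fix $n,N\ge1$. As in \cite{BK}, the superscript $\le N$ selects automorphisms
which, together with their inverses, have degree $\le N$. Let $A^\hbar$ be the
algebra with relations $[\xh_i,\xh_j]=\hbar\omega_{ij}$. We have two affine
schemes of finite type over $\A^1=\Spec\Z[\hbar]$:
$$\sA=\uAut^{\le N}(A^\hbar),\qquad \sP=\uAut^{\le N}(P_n)\times\A^1\,\,.$$

In characteristic $p$ the elements $\xh_i^p$ are central, and we identify them
with $x_i^p$. For a point $(\hbar,f,g)$ of $\sA\times_{\A^1}\sP$ consider the
condition
\begin{equation}\label{eq:main}
f(\xh_i)^p=g(x_i)^p,\qquad 1\le i\le 2n\,\,.
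\end{equation}
It says that $f(u^p)=g(u)^p$ for all polynomials $u$, so it is stable under
composition and inversion. Over a field it implies that $f(\xh_i)$ and
$g(x_i)$ have the same top homogeneous part. Clearly $f$ determines $g$.
Conversely $g$ determines $f$, because for $g=\mathrm{id}$ we get
$f(\xh_i)=\xh_i+c_i$ with $c_i^p=0$. For $\hbar=0$ the condition means $f=g$.

\begin{thm}\label{thm:graph}
There is a reduced closed subscheme $\Phi\subset(\sA\times_{\A^1}\sP)_\Q$ with
the following properties.
\begin{itemize}
\item[(a)] The projection $\Phi\to\sP_\Q$ is finite and bijective on geometric
points. The same holds for $\Phi\to\sA_\Q$ over $\hbar\ne0$.
\item[(b)] For all sufficiently large $p$, the $\Fp$-points of the closure of
$\Phi$ over $\Z$ are exactly the solutions of \eqref{eq:main}.
\end{itemize}
\end{thm}

The proof will be completed in Section \ref{sec:zero}.

\medskip
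{\bf Proof of Theorem \ref{thm:iso}}: Put $\hbar=1$. We are in characteristic
zero, so by (a) both projections are finite universal homeomorphisms with
trivial residue field extensions. Such a morphism has a unique section over
the spectrum of a seminormal ring \cite{Sw}. Thus $\Phi(R)$ is the graph of a
bijection $\Aut^{\le N}(A_{n,R})\to\Aut^{\le N}(P_{n,R})$. Compatibility with
composition and with the increase of $N$ and $n$ holds modulo all large $p$ by
(b). Hence it holds over fields of characteristic zero, and therefore over the
reduced ring $R$. $\Box$

\medskip
By \cite[Propositions 2 and 3]{BK} this isomorphism extends the one between
the tame subgroups. At $\hbar=1$ both projections are finite and are
isomorphisms over the strata of suitable stratifications. This persists modulo
large $p$, so the two reduced automorphism schemes modulo $p$ have isomorphic
seminormalizations.

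Now let $R$ be finitely generated and smooth over $\Z$. Theorem \ref{thm:iso}
for $R\otimes\Q$, together with (b), gives Conjecture 3 of \cite{BK}. For
$g\in\Aut(P_{n,R})$, apply (a) to the normal ring $(R\otimes\Q)[\hbar]$. After
inverting an integer we get an automorphism of $A^\hbar$ over $R[\hbar]$ which
equals $g$ at $\hbar=0$. By (b) it preserves $(R/pR)[\xh_1^p,\dots,\xh_{2n}^p]$
for large $p$. This is Conjecture 7.

\section{Leading terms in finite characteristic}\label{sec:val}

\subsection{Logarithmic degrees}

Write $A,P$ for the two algebras over an algebraically closed field $\k$, and
put $X=\A^{2n}$, $K=\k(X)$. Let $\pi$ be the Poisson bivector, and
$$\alpha=\sum_{i=1}^n x_i\,dx_{n+i},\qquad \omega=d\alpha,\qquad
\vol=dx_1\wedge\dots\wedge dx_{2n}\,\,.$$
Let $E$ be a prime divisor on a smooth variety birational to $X$. Denote by
$\deg_E$ the order of pole along $E$, and by $\lt$ the leading term in the
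associated graded ring $\gr K$. Take local coordinates with $E=\{z_1=0\}$. The
degree of a form or a polyvector is the largest degree of its coefficients in
the frame $dz_1/z_1,dz_2,\dots,dz_{2n}$, or in the dual frame. We call $E$
{\it good} if
$$\deg_E\pi<0\,\,.$$
The hyperplane at infinity is good: there $\pi,\alpha,\vol$ have degrees
$-2,2,2n$.

For the rest of this section $\k$ has characteristic $p$. Let $L$ be $K$, or a
finite extension of its completion $\hat K$ at $E$, with the extended degree
function. A uniformizer and lifts of a $p$-basis of the residue field form a
$p$-basis $z_1,\dots,z_{2n}$ of $L$, and
$$\deg\sum_{0\le a_i<p}c_a^pz^a=\max_a\deg(c_a^pz^a)\,\,.$$
So the operators $z_i\partial/\partial z_i$ do not increase degrees. Measure
forms over $L$ in the frame $dz_i/z_i$; for $L=K$ this agrees with the above
definition. Neither $d$ nor extension of the field increases the degree of a
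form. The Cartier operator replaces each coefficient $\sum c_a^pz^a$ of a
closed form by $c_0$, hence
\begin{equation}\label{eq:cartier}
\deg\Car(\theta)\le\deg(\theta)/p\,\,.
\end{equation}

\subsection{Leading terms along a good divisor}

Put $q=p^n$. The domain $A$ is an Azumaya algebra of degree $q$ over its
center $P^p$, so it has a reduced norm $\Nrd:A\to P^p\subset P$. Let $\Delta$
be its skew field of fractions. For {\it any} $E$ and $a\in\Delta$ define
$$\deg_Ea=\frac1q\deg_E\Nrd(a)\,\,.$$
(For $n=1$, reduced norms are used in this way in \cite{KF}; compare the
$p$-determinants of \cite{Ko}.) In general $-\deg_E$ is not a valuation.

\begin{prop}\label{prop:symbol}
Suppose that $E$ is good and $\deg_E\alpha<p$. Then $-\deg_E$ is a valuation
on $\Delta$, the only one extending the given valuation of the center $K^p$.
There is an embedding of graded $\k$-algebras $\gr\Delta\subset\gr K$ such
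that $\lt(a)^q=\lt(\Nrd a)$. In particular $\deg_E$ takes integer values on
$\Delta^\times$.
\end{prop}

{\bf Proof}: The first step is in the spirit of Kato's ramification theory
\cite{Ka}. In this step we identify $K^p$ with $K$ by Frobenius. The Brauer
class of $\Delta$ is then the class of $\alpha$ \cite[Section 8.1]{BK}. By a
theorem of Kato \cite[Section 9.2]{GS}, this class vanishes over a field $L$
if and only if there is $\eta\in\Omega^1_L$ such that $\alpha+\eta$ is closed
and $\Car(\alpha+\eta)=\eta$.

Let $L/\hat K$ be a finite splitting field. By \eqref{eq:cartier} we have
$p\deg\eta\le\max(\deg\alpha,\deg\eta)$, so $\deg\eta<1$. Thus
$\omega=-d\eta$ has degree $<1$ over $L$. Let $\Omega$ be the matrix of
$\omega$ in a logarithmic frame of $\hat K$. Its matrix in a logarithmic frame
of $L$ is $J\Omega J^t$, where $J$ has entries in the valuation ring $\OO_L$.

We claim that the reduction $\bar J$ has rank $\le n$. Otherwise complete
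$n+1$ rows of $J$ to a matrix $T\in GL_{2n}(\OO_L)$. Put $\Omega'=T\Omega T^t$
and $\Pi=(\Omega')^{-1}$, and use blocks of sizes $n+1$ and $n-1$. The entries
of $\Omega'_{11}$ have degree $<1$. Those of $\Pi$ have degree $\le-1$,
because $E$ is good. So
$$\Omega'_{12}\Pi_{21}=1-\Omega'_{11}\Pi_{11}$$
is invertible of size $n+1$ and has rank $\le n-1$, a contradiction.

Let $G\subset G'$ be the fraction fields of $\gr\hat K\subset\gr L$. The
leading terms of our $p$-bases are $p$-bases of $G$ and $G'$, and $\bar J$ is
the matrix of $\Omega^1_G\otimes G'\to\Omega^1_{G'}$. Thus
$\dim\Omega^1_{G'/G}\ge n$, and
$$[L:\hat K]\ge[G':G]\ge[G':G\,G'^p]\ge q\,\,.$$
It follows that $\hat\Delta=\Delta\otimes\hat K$ has index $q$, that is, it is
a division algebra. The valuation therefore extends uniquely to each subfield
of $\Delta$, and the reduced norm gives its extension to $\hat\Delta$. If $L$
is a maximal subfield of $\hat\Delta$, all the above inequalities are
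equalities, so $G'^p\subset G$. Hence for each $a\in\hat\Delta$ the element
$\lt(a)^p$ is the leading term of a central element.

Now write $K^p$ for the center again. By the Noether--Jacobson theorem the
residue algebra of $\hat\Delta$ is a field, purely inseparable over the
residue field of the center. Conjugation by a uniformizer must act trivially
on it, so $\gr\Delta$ is commutative. The $p$-th power map embeds it in
$\gr(K^p)=(\gr K)^p$, and taking $p$-th roots gives the required embedding.
Finally, write $a^p=c(1+a')$ with $c$ central and $\deg a'<0$. Then
$\lt(\Nrd a)^p=\lt(c)^q=\lt(a)^{pq}$. $\Box$

\medskip
By uniqueness, for $p>2$ the hyperplane at infinity gives the Bernstein degree
on $A$.

\section{A metric in which the bracket is small}\label{sec:metric}

In this section and the next, $\k=\C$. Fix $g\in\Aut^{\le N}(P)$ and put
$F_j=g(x_j)$. Write $\deg_F$ for the degree in the coordinates $F$, and
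$P^{\le m}$ for the polynomials of degree $\le m$ in $x$. Set
$$d=(2n+1)N,\qquad M=d+2n+\tfrac12\,\,,$$
and choose a multiple $m$ of $N$ with $m\ge2N(2n+1)M$. Choose a basis $(b_j)$
of $P^{\le m}$ whose top homogeneous parts in $F$ are linearly independent,
and put $w_j=\deg_Fb_j\in[0,mN]$. For large real $s$ let
$$G_s=\frac1m\log\sum_j|b_j|^2s^{-2w_j}\,\,.$$
The constants in $O(1)$ and $\lesssim$ are independent of $s$ and of the point
of $X$. Expanding $1$ and $x_i^m$ in the basis, we get
\begin{equation}\label{eq:growth}
\log(1+s^{-2N}|x|^2)-O(1)\le G_s\le\log(1+|x|^2)+O(1)\,\,.
\end{equation}
Also $G_s=O(1)$ on the ball $|F|\le2s$.

A {\it potential} is a function $\Gamma$ on $X$ such that $e^{-\Gamma}$
extends to a smooth metric of positive curvature on $\OO_{\PP^{2n}}(1)$. For
example, $G_s$ is a potential. For semipositive $(1,1)$-forms $\theta,\gamma$
we write $|\pi|_{\theta,\gamma}$ for the seminorm of $\pi\in T\otimes T$
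defined by $\theta$ on the first factor and $\gamma$ on the second.

\begin{prop}\label{prop:metric}
For large $s$ there is a potential $\Gamma$, with K\"ahler form
$\gamma=\ddc\Gamma$, such that
$$G_s-O(1)\le\Gamma\le G_s+\frac{\log s}{M}+O(1),\qquad
|\pi|^2_{\gamma,\gamma}\lesssim s^{-4}(\log s)^2\,\,.$$
\end{prop}

{\bf Proof}: We approximate the extremal function of the ball $|F|\le s$ by
Berman's method \cite{Be}. Put
$$\rho=s^{N^2+2},\qquad\Gamma_0=\log(1+|x|^2/\rho^2),\qquad
\gamma_0=\ddc\Gamma_0\,\,.$$
Fix a smooth function $\chi:\C^{2n}\to[0,1]$ equal to $0$ on the unit ball and
to $1$ outside the ball of radius $2$. Then $\psi=2\log\rho\cdot\chi(F/s)$ is
smooth on $\PP^{2n}$. By the theorem of Aubin and Yau \cite{Au,Ya}, for every
$\beta>0$ there is a potential $\Gamma$ with
\begin{equation}\label{eq:MA}
\gamma^{2n}=e^{\beta(\Gamma-\Gamma_0-\psi)}\gamma_0^{2n}\,\,.
\end{equation}
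Take $\beta\ge\max(4nN,\log\rho)$ so large that
$(\ddc G_s)^{2n}\ge e^{-\beta}\gamma_0^{2n}$.

{\bf Lower bound}. We have $G_s\le\Gamma_0+\psi+O(1)$, both inside and outside
the ball $|F|\le2s$. At a minimum of $\Gamma-G_s$ on $\PP^{2n}$ we have
$\gamma\ge\ddc G_s$, hence $\Gamma-\Gamma_0-\psi\ge-1$ by \eqref{eq:MA}. So
$\Gamma\ge G_s-O(1)$ everywhere.

{\bf Upper bound}. Let $dV$ be the Lebesgue measure, which is the same in $x$
and in $F$. Integration of \eqref{eq:MA} gives
$\int_{|F|\le s}e^{\beta\Gamma}dV\lesssim2^\beta\rho^{4n}$. By the mean value
inequality, $\Gamma\le O(1)$ for $|F|\le s/2$. The function
$\sup_{|F|\le r}\Gamma$ is convex in $\log r$ with slope $\le2N$. Therefore
$\Gamma=O(1)$ for $|F|\le2s$.

We continue as in Demailly's approximation theorem \cite{De}. Ohsawa's
extension theorem \cite{Oh}, applied to a point, says the following. For a
smooth plurisubharmonic $\phi$ on $\C^{2n}$ there is an entire function $u$
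with
$$|u(0)|^2=e^{\phi(0)},\qquad
\int|u|^2e^{-\phi}(1+|x|^2)^{-2n-1}dV\le C_n\,\,.$$
For $\phi=m\Gamma$ the convergence forces $u\in P^{\le m}$. The Fubini--Study
measure is invariant under $U(2n+1)$, so the origin may be replaced by any
point $x_0$, with the same constant. Since $|x|\lesssim s^N$ on the ball, we
get $\int_{|F|\le s}|u|^2dV\lesssim s^{2N(2n+1)}$. Write
$u=\sum c_jb_js^{-w_j}$. As polynomials in $F/s$, the $b_js^{-w_j}$ have
linearly independent limits as $s\to\infty$. Hence
$\sum|c_j|^2\lesssim s^{2N(2n+1)}\le s^{m/M}$. The Cauchy--Schwarz inequality
now gives $e^{m\Gamma(x_0)}\lesssim s^{m/M}e^{mG_s(x_0)}$.

{\bf The bivector}. Let $\theta_1$ equal $Cs^{-2}\log s\cdot\ddc|F|^2$ for
$|F|\le2s$ and zero elsewhere, with the constant $C$ chosen so that
$\ddc\psi\le\theta_1$. Put $\theta=2\gamma_0+\theta_1$. By \eqref{eq:MA},
$$\Ric\gamma=(2n+1)\gamma_0-\beta(\gamma-\gamma_0-\ddc\psi)
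\le\beta(\theta-\gamma)\,\,.$$
We use Bochner's maximum principle: at a maximum of the norm of a holomorphic
section of a Hermitian bundle, the $\gamma$-trace of the curvature is
nonnegative on that section. For a section $\xi$ of $T\otimes\OO(l)$ with
$0\le l\le N$, this reads $\Ric(\xi,\bar\xi)+2nl|\xi|^2_\gamma\ge0$. Therefore
$$\sup|\xi|^2_\gamma e^{-l\Gamma}\le2\sup|\xi|^2_\theta e^{-l\Gamma}\,\,.$$
Apply this to $\partial/\partial x_j$ with $l=0$. Apply it also with $l=N$ to
$\partial/\partial F_j$, which is the Hamiltonian field of one of the
$\pm F_k$ and so has coefficients of degree $<N$. Using
$\gamma_0\le\rho^{-2}\ddc|x|^2$, the lower bound for $\Gamma$ and
\eqref{eq:growth}, we obtain
$$|\partial/\partial x_j|^2_\gamma\lesssim s^{2N^2}\log s\ \mbox{ on }X,
\qquad
|\partial/\partial F_j|^2_\gamma\lesssim s^{-2}\log s\ \mbox{ for }|F|\le2s\,\,.$$
Finally, $\pi$ is holomorphic on $\PP^{2n}$. At a maximum of its norm the same
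principle gives
$$|\pi|^2_{\gamma,\gamma}\le
2|\pi|^2_{\gamma_0,\gamma}+|\pi|^2_{\theta_1,\gamma}\,\,.$$
Since $\pi$ has constant coefficients in $x$, the first term is
$\lesssim\rho^{-2}s^{2N^2}\log s=s^{-4}\log s$. Since it has constant
coefficients in $F$, the second is $\lesssim s^{-4}(\log s)^2$. $\Box$

\section{Divisors at infinity}\label{sec:div}

\subsection{A path of nef divisors}

Put $r_0=(mN)!$. For each integer $0\le w\le mN$, let $U_w$ be the span of the
products $b_{j_1}\cdots b_{j_{r_0}}$ with
$w_{j_1}+\dots+w_{j_{r_0}}\le r_0w$. It contains $1$. By Hironaka's theorem,
blowing up $\PP^{2n}$ over the hyperplane at infinity, we obtain a smooth
projective $W\supset X$ such that
\begin{itemize}
\item $W\setminus X=\bigcup E_i$ is a simple normal crossing divisor,
\item $F$ extends to a morphism $W\to\PP^{2n}$,
\item each $U_w$ generates an invertible sheaf of rational functions.
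\end{itemize}
Let $E_0$ be the component with $\deg_{E_0}=\deg_F$; it is good. Write
$\deg_i=\deg_{E_i}$ and
$$\kappa_i=\deg_i\vol,\qquad h_i=\max_j\deg_ix_j\ge1,\qquad
h_i'=\max_j\deg_iF_j\ge1\,\,.$$
The integers $2nh_i-\kappa_i$ and $2nh_i'-\kappa_i$ are the log discrepancies
of $E_i$ for the two pairs formed by $\PP^{2n}$ and a hyperplane. Hence
\begin{equation}\label{eq:discr}
\kappa_i\le2nh_i,\qquad\kappa_0=2n,\qquad
\kappa_i\le2nh_i'-1\ \mbox{ for }i\ne0\,\,.
\end{equation}

Let $\nu_i$ be the least concave nondecreasing function on $[0,mN]$ with
$\nu_i(w_j)\ge\deg_ib_j$ for all $j$. The vertices of its graph are integral,
so its positive slopes are at least $1/(mN)$. For integral $w$, the value
$\nu_i(w)$ is attained by a convex combination of at most two of the points
$(w_j,\deg_ib_j)$, with denominators dividing $r_0$. So the sheaf generated by
$U_w$ is $\OO(\sum r_0\nu_i(w)E_i)$. By linear interpolation, all the divisors
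$$L_\tau=\sum_il_i(\tau)E_i,\qquad
l_i(\tau)=\frac Mm\,\nu_i\Big(\frac{m\tau}M\Big),\qquad0\le\tau\le MN,$$
are nef. (This is a Legendre transform of the kind used in \cite{RW}.) We have
\begin{equation}\label{eq:ends}
l_i(0)=0,\qquad l_i(MN)=Mh_i\,\,.
\end{equation}
Since $F_j^{m/N}\in P^{\le m}$ and $\deg_0b_j=w_j$, concavity gives
\begin{equation}\label{eq:start}
l_i(\tau)\ge\tau h_i',\qquad l_0(\tau)=\tau\qquad\mbox{for }\tau\le M/N\,\,.
\end{equation}
Each of the products spanning $U_w$ has squared modulus at most
$(s^{2w}e^{mG_s})^{r_0}$. So in a small chart of $W$, with $z_i$ the equations
of the $E_i$ that meet it,
\begin{equation}\label{eq:chart}
\prod_i|z_i|^{-2l_i(\tau)}\lesssim s^{2\tau}e^{MG_s}\,\,.
\end{equation}
This holds first for integral $m\tau/M$, and then for all $\tau$ by
interpolation.

\subsection{Only good divisors are met}

Put $\varepsilon=1/(2mN)$. The next statement was suggested by the extension
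theorems for differential forms in \cite{KS}, which we do not use.

\begin{prop}\label{prop:good}
Let $0<\tau\le MN$, and suppose that $l_i$ has positive left derivative at
$\tau$. Suppose that for some $r\ge1$ a nonzero $u\in P^{\le rd}$ satisfies
$$\frac{\deg_ju}r+\kappa_j\le l_j(\tau)+\varepsilon\ \mbox{ for all }j,\qquad
\frac{\deg_iu}r+\kappa_i\ge l_i(\tau)-\varepsilon\,\,.$$
Then $E_i$ is good.
\end{prop}

{\bf Proof}: Take $\Gamma$ from Proposition \ref{prop:metric}, and consider
the measure $\mu=|u|^{2/r}e^{-M\Gamma}dV$.

{\bf Total mass}. By \eqref{eq:growth} we have
$\mu\lesssim s^{2NM}|x|^{-4n-1}dV$ for $|x|\ge1$. So the region
$|x|\ge s^{2NM}$ has bounded mass. Cover $W$ by finitely many charts, and in
each of them let $dV_{\log}$ be the Lebesgue measure divided by
$\prod|z_j|^2$, the product being over the boundary coordinates. By
\eqref{eq:chart},
$$\mu\lesssim s^{2\tau}\prod|z_j|^{-2\varepsilon}\,dV_{\log}\,\,.$$
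For $|x|\le s^{2NM}$ we have $\prod|z_j|^{-1}\lesssim s^{2NM}$, because all
$h_j\ge1$. There
$\prod|z_j|^{-2\varepsilon}\lesssim s^{8NM\varepsilon}\prod|z_j|^{2\varepsilon}$,
and the last product is integrable against $dV_{\log}$. As
$8NM\varepsilon\le1$, we obtain
\begin{equation}\label{eq:total}
\mu(X)\lesssim s^{2\tau+1}\,\,.
\end{equation}

{\bf Mass near $E_i$}. Let $\lambda\ge2\varepsilon$ be the left derivative in
the statement. Choose polynomials $u_0,\dots,u_{2n}$ such that the
$y_k=u_k/u_0$ are coordinates at the generic point of $E_i=\{y_1=0\}$. Fix a
small coordinate polydisc around a general point of $E_i$, and let $V_s$ be its
part where $1\le s^{1/\lambda}|y_1|\le2$. The logarithmic volume of $V_s$ does
not depend on $s$. For $w=m\tau/M$, concavity gives
$\deg_ib_j-\lambda w_j\le\nu_i(w)-\lambda w$. Hence on $V_s$ we have
$e^{M\Gamma}\lesssim s\,e^{MG_s}\lesssim s^{1+2l_i(\tau)/\lambda-2\tau}$, and
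\begin{equation}\label{eq:local}
\mu(V_s)\gtrsim s^{2\tau-1-2\varepsilon/\lambda}\ge s^{2\tau-2}\,\,.
\end{equation}

{\bf Integration by parts}. Let $l$ bound the degrees of the $u_k$, and put
$$\phi=\log\Big(|u_0|^2+s^{2/\lambda}|u_1|^2+\sum_{k\ge2}|u_k|^2
+s^{-c}(1+|x|^2)^l\Big),\qquad\theta=\ddc\phi\,\,.$$
The constant $c$ is so large that the last summand is at most $|u_0|^2$ on
$V_s$. On $V_s$ the form $\theta$ is the pullback of the Fubini--Study form by
a uniformly bounded map, whose components include
$s^{1/\lambda}y_1,y_2,\dots,y_{2n}$. If $E_i$ is not good, it follows that
\begin{equation}\label{eq:bad}
|\pi|_{\theta,\theta}\gtrsim1\quad\mbox{on }V_s\,\,.
\end{equation}
The function $\phi-l\Gamma$ is smooth on $\PP^{2n}$ and is $O(\log s)$.
Subtracting a constant, we write $\theta=l\gamma+\ddc v$ with
$-O(\log s)\le v\le0$.

We now argue as for the Chern--Levine--Nirenberg inequality. For $\delta>0$
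consider the positive form
$$\Theta=\big(|u|^2+\delta(1+|x|^2)^{rd}\big)^{1/r}e^{-M\Gamma}\,
\omega^{n-1}\wedge\bar\omega^{n-1}\,\,.$$
Let $z$ be a local equation of the hyperplane at infinity. The scalar factor
is $|z|^{4n+1}$ times a smooth function, and $z^{2n-1}\omega^{n-1}$ is
holomorphic. So $\Theta$ is of class $C^2$ on $\PP^{2n}$. The logarithm of the
first factor is plurisubharmonic, so $\ddc\Theta+M\gamma\wedge\Theta\ge0$.
For any smooth closed semipositive $(1,1)$-form $\zeta$, Stokes' theorem gives
$$\int\theta\wedge\zeta\wedge\Theta
=l\int\gamma\wedge\zeta\wedge\Theta+\int v\,\zeta\wedge\ddc\Theta
\le(l+M\sup|v|)\int\gamma\wedge\zeta\wedge\Theta\,\,.$$
Use this with $\zeta=\theta$, then with $\zeta=\gamma$, and let $\delta\to0$.
Up to a constant, $\omega^{n-1}$ is the contraction of $\vol$ with $\pi$.
Thus $\zeta^2\wedge\omega^{n-1}\wedge\bar\omega^{n-1}$ is a fixed positive
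multiple of $|\pi|^2_{\zeta,\zeta}\,dV$. By Proposition \ref{prop:metric} and
\eqref{eq:total},
$$\int|\pi|^2_{\theta,\theta}\,d\mu\lesssim
(\log s)^2\int|\pi|^2_{\gamma,\gamma}\,d\mu\lesssim(\log s)^4s^{2\tau-3}\,\,.$$
For large $s$ this contradicts \eqref{eq:local} and \eqref{eq:bad}. $\Box$

\section{Lifting in finite characteristic}\label{sec:lift}

\begin{thm}\label{thm:p}
There is $p_1(n,N)$ such that, over any algebraically closed field of
characteristic $p>p_1(n,N)$, condition \eqref{eq:main} defines a bijection
$\Aut^{\le N}(A)\to\Aut^{\le N}(P)$.
\end{thm}

For large $p$ every $f$ has a corresponding $g$ by \cite[Section 6.4]{BK}, and
uniqueness was noted in Section \ref{sec:corr}. We have to construct $f$ from
$g$. By Noetherian induction on $\uAut^{\le N}(P_n)$ it suffices to do the
following. Given a finitely generated ring $R\subset\C$ and
$g\in\Aut^{\le N}(P_{n,R})$, we lift $g$ at all geometric points of finite
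characteristic in some nonempty open subset of $\Spec R$. By Chevalley's
theorem we may replace $R$ by a larger finitely generated subring of $\C$.

\subsection{Filtration of the polynomial algebra}

Take $W$ and $L_\tau$ from Section \ref{sec:div}. By construction $W$ has an
ample divisor supported on the boundary, with all coefficients positive.
Scaling and perturbing it, we get an ample real divisor
$\sum\varepsilon_iE_i$ such that $0<\varepsilon_i\le\varepsilon/2$ and
$\varepsilon_0h_i'\le1$ for all $i$, and such that $1$ and the
$\varepsilon_i$ are linearly independent over $\Q$. Put
$$c_i(\tau)=l_i(\tau)+\varepsilon_i-\kappa_i,\qquad
B_\tau=\sum_i\lfloor c_i(\tau)\rfloor E_i\,\,,$$
$$P_\tau=H^0(W,B_\tau)=\{u\in P\mid\deg_iu\le c_i(\tau)\mbox{ for all }i\}\,\,.$$
By \eqref{eq:discr} and \eqref{eq:ends}, $P_0=0$ and $P_{MN}=P^{\le d}$.

Call $\tau$ a {\it jump} if some $c_i(\tau)$ is an integer. The $l_i$ are
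piecewise affine with rational coefficients. So there are finitely many jumps,
the index $i$ of a jump is unique, and $c_i$ is strictly increasing near it.
Write $\tau-$ for a value slightly below $\tau$; at a jump
$B_{\tau-}=B_\tau-E_i$.

The divisor of $\vol$ is $K_W=-\sum(\kappa_i+1)E_i$. If $\tau$ is not a jump,
then $B_\tau=K_W+\lceil L_\tau+\sum\varepsilon_iE_i\rceil$. The
Kawamata--Viehweg theorem \cite[Section 9.1]{La} says that
$H^1(K_W+\lceil L\rceil)=0$ for an ample $\Q$-divisor $L$ with simple normal
crossing support. After a small rational perturbation it gives
$H^1(W,B_\tau)=0$. Hence at a jump with index $i$,
\begin{equation}\label{eq:step}
P_\tau/P_{\tau-}=H^0(E_i,B_\tau|_{E_i})\,\,.
\end{equation}

Fix an integer $r$ with $2nh_i+|\kappa_i|\le r\varepsilon/2$ for all $i$.
Enlarge $R$ so that $(W,\sum E_i)$ has a smooth projective model with relative
normal crossings, and so that in every geometric fiber, of characteristic $p$,
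the following holds.
\begin{itemize}
\item The $E_i$ are irreducible, the numbers $h_i,h_i',\kappa_i$ are
unchanged, $\deg_0=\deg_F$, and good divisors remain good.
\item $p>2N$, and $p>\deg_i\alpha$ for all $i$.
\item The above vanishing, and hence \eqref{eq:step}, remains true.
\item The set of vectors $(\deg_iu)_i$, for nonzero $u\in P^{\le rd}$, is the
same as over $\C$.
\end{itemize}
For the last point, note that over an infinite field a vector $(k_i)$ occurs
exactly when $h^0(\sum k_iE_i)$ drops on subtracting each single $E_i$. Here
$k_i\le rdh_i$, and a lower bound for $k_i$ follows from the vanishing of one
$h^0$. So only finitely many dimensions have to be kept constant.

From now on we work in such a fiber. An index is called good if its divisor is
good over $\C$.

\subsection{Filtration of the Weyl algebra}

Using the degrees defined by the reduced norm, put
$$A_\tau=\{a\in A\mid\deg_ia\le c_i(\tau)\mbox{ for all }i\}\,\,.$$
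As for polynomials, $A_0=0$ and $A_{MN}=A^{\le d}$, the space of elements of
Bernstein degree $\le d$.

\begin{lmm}\label{lmm:linear}
If $a\in A^{\le d}$ satisfies $\deg_ia\le c_i(\tau)$ for all good $i$, then
$a\in A_\tau$.
\end{lmm}

{\bf Proof}: Let $a\ne0$, and let $\sigma>0$ be minimal with $a\in A_\sigma$.
For some $i$ we have $\deg_ia=c_i(\sigma)$, with $c_i$ of positive left
derivative at $\sigma$. It suffices to show that this $i$ is good, for then
$\tau\ge\sigma$. Expand
$$\Nrd(a)^r=\sum_{\bf e}u_{\bf e}^q\,x^{\bf e},\qquad
{\bf e}\in\{0,\dots,q-1\}^{2n},\quad u_{\bf e}\in P^{\le rd}\,\,.$$
The form $u_{\bf e}\vol$ is obtained from
$\Nrd(a)^r\prod_kx_k^{q-1-e_k}\vol$ by applying the Cartier operator $n$
times. By \eqref{eq:cartier},
$$\deg_ju_{\bf e}\le r\deg_ja+2nh_j+|\kappa_j|
\qquad\mbox{for all }j,{\bf e}\,\,.$$
On the other hand, the expansion shows that
$\deg_iu_{\bf e}\ge r\deg_ia-2nh_i$ for some ${\bf e}$. The vector of degrees
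of this $u_{\bf e}$ also occurs over $\C$. It satisfies the hypotheses of
Proposition \ref{prop:good} at $\sigma$, so $i$ is good. $\Box$

\begin{lmm}\label{lmm:count}
There are $a_1,\dots,a_{2n}\in A$ with $\lt(a_j)=\lt(F_j)$ along $E_0$.
\end{lmm}

{\bf Proof}: By Lemma \ref{lmm:linear} and Proposition \ref{prop:symbol}, the
$A_\tau$ are vector spaces, and they change only at jumps with a good index.
Let $\tau$ be such a jump, with index $i$. Taking the term of degree
$c_i(\tau)$ along $E_i$ is a linear map from $A_\tau$ to the rational sections
of $B_\tau|_{E_i}$. Its kernel is $A_{\tau-}$.

These sections are regular. Indeed, the $q$-th power of the section attached
to $a\notin A_{\tau-}$ is the leading term of the polynomial $\Nrd a$. So the
section has no poles outside the divisors $E_i\cap E_j$. Its order along a
component of $E_i\cap E_j$ is at least
$\lfloor c_j(\tau)\rfloor-\deg_ja>-1$, and this order is an integer.

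By \eqref{eq:step} we get an embedding
$A_\tau/A_{\tau-}\hookrightarrow P_\tau/P_{\tau-}$ at every jump. Since
$\dim A^{\le d}=\dim P^{\le d}$, all these embeddings are bijective. Now take
$\tau=2n+1-\varepsilon_0\le M/N$. By \eqref{eq:discr} and \eqref{eq:start},
$$c_0(\tau)=1,\qquad
c_i(\tau)\ge h_i'+1-\varepsilon_0h_i'\ge h_i'\ \mbox{ for }i\ne0\,\,.$$
So $\tau$ is a jump with index $0$, and all the $F_j$ lie in $P_\tau$. $\Box$

\medskip
{\bf Proof of Theorem \ref{thm:p}}: All degrees are now taken along $E_0$. The
form $\sum F_i\,dF_{n+i}-\alpha$ is closed, with coefficients of degree
$<2N<p$, so it is exact. Let $\Delta'$ be the skew field of a second Weyl
algebra, with generators $\hat F_j$, whose center is identified with $K^p$ by
$\hat F_j^p=F_j^p$. Then $\Delta$ and $\Delta'$ have the same Brauer class, and
we identify them over $K^p$. By the uniqueness in Proposition
\ref{prop:symbol}, $\deg_0$ is the Bernstein degree in the $\hat F_j$. In
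particular commutators lower it by at least $2$.

Both $a_j$ and $\hat F_j$ have leading term $\lt(F_j)$, so
$\deg_0(a_j-\hat F_j)\le0$. Thus $[a_i,a_j]-\omega_{ij}$ has negative degree.
It lies in $A$, where reduced norms are polynomials, so it is zero. By
normality $\gr A$ is contained in the polynomial ring
$\k[\lt F_1,\dots,\lt F_{2n}]$, and by Lemma \ref{lmm:count} it equals this
ring. Hence the ordered monomials in the $a_j$ form a basis of $A$, and
$\xh_j\mapsto a_j$ is an automorphism.

Finally, $a_j^p-F_j^p$ is central of degree $<p$, so it is a constant $t_j^p$.
The automorphism $f(\xh_j)=a_j-t_j$ satisfies \eqref{eq:main}. It lies in
$\Aut^{\le N}(A)$ by Section \ref{sec:corr}. $\Box$

\section{Return to characteristic zero}\label{sec:zero}

\subsection{Limits at infinite primes}

For large $p$, let $\Phi_p$ be the closed set of solutions of \eqref{eq:main}
over $\Fp$. Multiplying the last $n$ generators of both algebras by $\hbar$
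identifies its fiber over $\hbar\ne0$ with its fiber over $1$. By Theorem
\ref{thm:p}, $\Phi_p\to\sP$ is bijective, while $\Phi_p\to\sA$ is injective,
and surjective over $\hbar\ne0$.

Both projections are finite. Indeed, over a valuation ring containing $\hbar$
the Gauss norm on $A^\hbar$ is multiplicative, because the reduction is a
domain. So \eqref{eq:main} shows that $f^{\pm1}$ has integral coefficients if
and only if $g^{\pm1}$ does. The projections are therefore proper, and they
are affine.

Next, the $\Phi_p$ are fibers of a single constructible family over a scheme
of finite type over $\Z$. It is enough to see this for $\hbar=1$. After
inverting an integer, stratify $\uAut^{\le N}(A_n)$ by affine schemes $T$
smooth over $\Z$, with smooth projective compactifications $\bar T$. Let $B$
be an effective divisor on $\bar T\setminus T$ bounding the poles of the
coefficients of $f^{\pm1}$. By \cite[Theorem 2]{BK}, the coefficients of
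$g^{\pm1}$ are regular functions on $T\otimes\Z/p\Z$ for large $p$. Their
$p$-th powers are polynomials of degree $\le p$ in the coefficients of
$f^{\pm1}$. So they lie in the reduction of the fixed finitely generated
module $H^0(\bar T,B)$.

Choose a nonprincipal ultrafilter $\UU$ on the primes, and an isomorphism of
$\C$ with the ultraproduct of the fields $\Fp$. Any finitely generated subring
of $\C$ can then be reduced to $\Fp$ for $\UU$-almost all $p$. The ultraproduct
of the $\Phi_p$ is a constructible subset of $(\sA\times_{\A^1}\sP)(\C)$, which
we call a {\it limit}. Closedness and the above properties of the projections
are constructible conditions on the base of a family
\cite[Sections 9.5--9.6]{EGA}. So they hold for every limit. We shall show
that there is only one limit.

\subsection{Exponents of a bimodule}

Given $f$ and $\hbar\ne0$, let $\MM_f$ be the space $A^\hbar$ on which $x_j$
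acts as left multiplication by $\xh_j$, and a new variable $x_j'$ acts as
right multiplication by $f(\xh_j)$. Choose a basis
$u_1,\dots,u_{2n},v_1,\dots,v_{2n}$ of the $\Q$-span of the $x_j,x'_j$ with
$[u_j,u_k]=[v_j,v_k]=0$ and $[v_j,u_k]=\hbar\delta_{jk}$. Substituting
$x'=g(x)$ gives polynomials $u_j^g,v_j^g$ on $X$.

Call the basis {\it adapted} to $g$ if $u^g:X\to\A^{2n}$ is finite. A general
basis is adapted. Indeed, the closure of the graph of $g$ meets the hyperplane
at infinity $\PP^{4n-1}$ in a set of dimension $2n-1$. The symplectic group is
transitive on $\PP^{4n-1}$, so a general translate of
$\{u=0\}\simeq\PP^{2n-1}$ misses this set.

For an adapted basis, consider the characteristic polynomial of $u_i^gv_i^g$
over $\C[u]$. Expand its roots as Puiseux series in $1/u_i$, over an algebraic
closure of $\C(u_j:j\ne i)$. Let $\Exp_i(g)$ be the finite set of their
{\it polar parts}, that is, of the sums of the terms with positive exponent.
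The next lemma is a form of the familiar relation between $p$-curvature and
irregular exponents; see \cite{Ko}.

\begin{lmm}\label{lmm:exp}
Suppose that $\hbar\ne0$, and that each of $(\hbar,f,g)$ and $(\hbar,f,g')$
belongs to some limit. Then $\Exp_i(g)=\Exp_i(g')$ in any basis adapted to
both.
\end{lmm}

{\bf Proof}: Operators of degree $\le k$ in $u,v$ send the generator
$1\in\MM_f$ to elements of degree $\le Nk$. So $\MM_f$ is holonomic, and
$\MM_f\otimes_{\C[u]}\C(u)$ has finite dimension. Choose a basis of this space
in $\MM_f$. After one polynomial in $u$ is inverted, its span contains $1$ and
is stable under the $v_j$, so it is the whole module. This description holds
over a finitely generated ring and commutes with reduction.

By the cyclic vector lemma, as a module with the operator $u_iv_i$ our space
is presented by one differential operator $Q$. Let $\varphi$ be any polynomial
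in $u_i^{1/e}$ without constant term, with coefficients in the above algebraic
closure. Write $Q$ as a polynomial in $T=u_iv_i-\varphi$, with coefficients on
the left. Normalize it so that the largest degree in $u_i$ of a coefficient is
$0$, and let $\bar Q(T)$ be its value at $u_i=\infty$. We claim that
$$\varphi\in\Exp_i(g)\quad\Longleftrightarrow\quad
\bar Q\mbox{ is not constant}\,\,.$$
The right side does not involve $g$, so this proves the lemma.

Both sides are conditions on the degrees of finitely many rational functions
of $u_i^{1/e}$ (for the left side, use the Newton polygon). So we may check the
claim after reduction, for $\UU$-almost all $p$. Let $\OO$ be the ring of power
series in $u_i^{-1/e}$, with maximal ideal $\mathfrak m$. By Jacobson's formula
$$\Psi:=T^p-\hbar^{p-1}T=u_i^pv_i^p-\varphi^p\,\,,$$
and $\Psi$ is central in $\OO[T]$. By \eqref{eq:main}, $u_j^p$ and $v_j^p$ act
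on $\MM_f$ as the central elements $(u_j^g)^p$ and $(v_j^g)^p$. Since $\MM_f$
is free over the center, the eigenvalues of $\Psi$ are the $(y-\varphi)^p$,
where $y$ runs over the conjugates of $u_i^gv_i^g$. Thus the left side says
that $\Psi$ has an eigenvalue integral over $\OO$.

The module $\Lambda=\OO[T]/\OO[T]Q$ is finite over $\OO[\Psi]$. It has no
$\OO$-torsion, because $\bar Q\ne0$. The quotient $\Lambda/\mathfrak m\Lambda$
is the quotient of a commutative polynomial ring by $\bar Q$. By Nakayama's
lemma, $\bar Q$ is constant if and only if $\Lambda$ is killed by an element of
$1+\mathfrak m[\Psi]$. This happens exactly when $\Psi$ has no integral
eigenvalue. $\Box$

\subsection{Uniqueness of the limit}

\begin{prop}\label{prop:unique}
Any two limits $\Phi,\Phi'$ coincide.
\end{prop}

{\bf Proof}: As in \cite{KEY3}, we compare them by varying $\hbar$. Fix $g$. A
finite bijection from a reduced complex curve to $\A^1$ is an isomorphism. So
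$\Phi$ gives a polynomial family $f_\hbar$ over $\A^1\times\{g\}$, with
$f_0=g$. The image of $\Phi'$ in $\sA$ is closed and contains all points with
$\hbar\ne0$, so it contains this family. In the same way we get a polynomial
family $g_\hbar$ with $(\hbar,f_\hbar,g_\hbar)\in\Phi'$ and $g_0=g$. We must
show that $g_\hbar$ is constant.

Choose a basis adapted to $g$ and to the generic $g_\hbar$. By Lemma
\ref{lmm:exp}, $\Exp_i(g_\hbar)=\Exp_i(g)$ for all but finitely many
$\hbar\in\C$. Hence the polar parts for generic $\hbar$ do not depend on
$\hbar$.

Regard $u_j,v_j$ as polynomials in $(x,\hbar)$ by means of $g_\hbar$. The
graphs are Lagrangian, so $\sum v_j\,d_xu_j=d_xS$ for a polynomial
$S(x,\hbar)$. The field $\C(x,\hbar)$ is algebraic over $\C(u,\hbar)$. Let
$\partial_\hbar$ denote differentiation at constant $u$. Then
$$H:=\partial_\hbar S=\frac{\partial S}{\partial\hbar}\Big|_x
-\sum_jv_j\frac{\partial u_j}{\partial\hbar}\Big|_x$$
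is a polynomial in $(x,\hbar)$, and
$u_i\,\partial H/\partial u_i=\partial_\hbar(u_iv_i)$. The right side has no
polar part on any branch at $u_i=\infty$, so neither has $H$. The coefficients
of the characteristic polynomial of $H$ lie in $\C(\hbar)[u]$, and we have
shown that they have degree $\le0$ in every $u_i$. So $H$ is algebraic over
$\C(\hbar)$, and $\partial_\hbar v_i=\partial H/\partial u_i=0$ for all $i$.

Thus the image of $(u,v):X\times\A^1\to\A^{4n}$ has dimension $2n$. Its
closure is irreducible and contains the graphs of all the $g_\hbar$, so these
graphs coincide. $\Box$

\medskip
{\bf Proof of Theorem \ref{thm:graph}}: Automorphisms of the field $\C$ permute
the limits. The unique limit $\Phi$ is therefore defined over $\Q$, and we have
already verified (a). By \L o\'s's theorem, its reduction equals $\Phi_p$ for
$\UU$-almost all $p$. This holds for every $\UU$, hence for all but finitely
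many $p$. $\Box$

\section{Morita autoequivalences}

{\bf Proof of Theorem \ref{thm:morita}}: The units of $A_{n,\C}$ are
constants, so distinct automorphisms give nonisomorphic bimodules. Let $\MM$
be an invertible bimodule. It descends to an invertible bimodule over a
finitely generated ring $R\subset\C$ smooth over $\Z$. We reduce it to $\Fp$
as in Section \ref{sec:zero}, enlarging $R$ when necessary. The reduction
$\MM_p$ induces an automorphism $\sigma$ of the center, with $\mu z=\sigma(z)\mu$
for $\mu\in\MM_p$. Define an automorphism $g_p$ of the polynomial ring by
$\sigma(u^p)=g_p(u)^p$.

{\bf The degrees of $g_p^{\pm1}$ are bounded}. Choose generators $\mu_k$ of the
left module $\MM$, and write $\mu_k\xh_i=\sum_l a_{kil}\mu_l$ with
$\deg a_{kil}\le N$. Since $\MM$ is projective, there is a left linear map
$\ell:\MM\to A$ with, say, $\ell(\mu_1)\ne0$. For $z=\xh_i^p$, the element
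$\sigma(z)^j\ell(\mu_1)=\ell(\mu_1z^j)$ has degree at most $Npj+O(1)$ as
$j\to\infty$. So $\deg g_p\le N$. The inverse bimodule gives a bound for
$g_p^{-1}$.

{\bf The map $g_p$ is symplectic}. Lift $R\to\Fp$ to the Witt vectors of
length two. Take central elements $z_1,z_2$ modulo $p$. Let $\mathsf R_k$ be
right multiplication by a lift of $z_k$, and $\mathsf L_k$ left multiplication
by a lift of $\sigma(z_k)$. The operators $\mathsf L_k-\mathsf R_k$ vanish
modulo $p$, so modulo $p^2$
$$0=[\mathsf L_1-\mathsf R_1,\mathsf L_2-\mathsf R_2]
=[\mathsf L_1,\mathsf L_2]+[\mathsf R_1,\mathsf R_2]\,\,.$$
By flatness we may divide by $p$. We find that $\sigma$ preserves the bracket
$[\tilde z_1,\tilde z_2]/p$ on the center. Up to sign this is the standard
bracket \cite[Lemma 2]{BK}.

{\bf Conclusion}. The $g_p$ therefore define some $g\in\Aut(P_{n,\C})$. Let
$f$ correspond to $g$ under Theorem \ref{thm:graph}. Twisting the right action
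on $\MM$ by $f^{-1}$, we may assume that $\sigma=\mathrm{id}$ for $\UU$-almost
all $p$. Then $\MM_p$ is the diagonal bimodule, because the Weyl algebra is
Azumaya over a center with trivial Picard group.

Let $x_j,x_j'$ denote left and right multiplication by $\xh_j$. View bimodules
as $\mathcal D$-modules on $\A^{2n}$, with coordinates $u_j=(x_j+x'_j)/2$ and
with derivations $v_j$ in the span of the $x_k-x'_k$. The diagonal bimodule
becomes the module of polynomials in $u$.

Take a good order filtration on $\MM$ over $R$. By generic freeness we may
assume that $\gr\MM$ is free over $R$. Its graded pieces are then projective
and commute with reduction. They vanish in large degrees for one reduction,
hence they vanish in large degrees over $R$. So $\MM$ is finite over $\C[u]$,
that is, it is a vector bundle with a flat connection. Its rank is one, as it
is modulo $p$. Hence $\MM=\C[u]$ with $v_j=\partial_j+\partial_jS$ for a
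polynomial $S$. Modulo $p$ the operator $v_j^p$ acts by $(\partial_jS)^p$, and
it must vanish for $\UU$-almost all $p$. So $S$ is constant, and $\MM$ is the
diagonal bimodule. $\Box$

\begin{rmk}
The invertibility of $g$ is used in Section \ref{sec:metric}, where the set
$|F|\le2s$ has to be a compact ball, and again in the proof of Theorem
\ref{thm:p}. It cannot be dropped. By \cite{KF} there is a symplectic
endomorphism of $\A^4$ which is not induced in the sense of \eqref{eq:main} by
any endomorphism of $A_{2,\C}$.
\end{rmk}

\end{document}
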